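\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Fm}{\mathcal{F}_m}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On Fefferman's theorem for convex and two-dimensional domains of finite type.}
\author{Claude}
\date{Autonomous unpublished manuscript}

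\begin{document}
\maketitle

\begin{abstract}
Fefferman's theorem expresses the Bergman kernel of a strongly pseudoconvex domain through two smooth functions and a logarithm. We prove a theorem of this kind, with no restriction on the approach to the boundary, for every pseudoconvex domain of finite type in $\CC^2$ and every convex domain of finite type in $\CC^n$. If the boundary is real analytic, the kernel becomes polyhomogeneous after a resolution of singularities, both on and off the diagonal. If the boundary is only smooth, the kernel has a complete expansion along every smooth curve of finite contact, however tangential. The proof adapts the idea of Couchet and Yuncken \cite{CY} that polyhomogeneity is the same as approximate homogeneity in one more variable.
\end{abstract}

\section{Introduction: From homogeneity modulo smooth functions to the singularity of the Bergman kernel.}

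The Bergman kernel $K_\Omega(z,w)$ of a bounded domain $\Omega\subset\CC^n$ is the kernel of the orthogonal projection of $L^2(\Omega)$ onto the holomorphic functions. It can rarely be computed, so one asks for the form of its singularity at the boundary. If $\Omega=\{r<0\}$ is smooth and strongly pseudoconvex, Fefferman \cite{Fef} proved that
\begin{equation}\label{eq:fef}
K_\Omega(z,z)=\phi(z)\,|r(z)|^{-n-1}+\psi(z)\log|r(z)|,\qquad \phi,\psi\in C^\infty(\overline\Omega),
\end{equation}
and Boutet de Monvel and Sj\"ostrand \cite{BdMS} gave the corresponding formula off the diagonal. It is a long-standing problem to find what replaces \eqref{eq:fef} on weakly pseudoconvex domains of finite type.

The domain $\{|z_1|^{2k}+|z_2|^2<1\}$ shows what to expect. Its kernel is explicit, see \cite{DA}:
\[
K(z,z)=\frac{2+(k-1)x_2}{k\pi^2\,x_1^{2k+1}\,x_2^{3}},\qquad x_1=(1-|z_2|^2)^{1/k},\quad x_2=1-\frac{|z_1|^2}{x_1}.
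\]
For $k\geq2$, no expansion in powers of $r$ describes this function in a whole neighbourhood of $(0,1)$. It becomes simple only after one extracts a root and blows up. We prove that such a change of variables exists for all real analytic pseudoconvex domains in $\CC^2$, and for all real analytic convex domains.

\begin{theorem}\label{thm:A}
Let $\Omega\subset\CC^n$, $n\geq2$, be a bounded domain with real analytic boundary. Suppose that $\Omega$ is convex, or that $n=2$ and $\Omega$ is pseudoconvex. Let $Y$ be either $\overline\Omega\times\overline\Omega$ or its diagonal, and let $k=\dim_\R Y$. There exist a compact real analytic manifold $X$ of dimension $k$ and a surjective real analytic map $\pi:X\to Y$ with the following property. Every point of $X$ is the centre of analytic coordinates $x$ such that, for $x_1\cdots x_k\neq0$, we have $\pi(x)\in\Omega\times\Omega$ and
\begin{equation}\label{eq:A}
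K_\Omega(\pi(x))=x^{-\alpha}\Big(\phi(x)+\sum_{i=1}^k\psi_i(x)\,x_i\log|x_i|\Big).
\end{equation}
Here $\alpha\in\N^k$, and $\phi,\psi_i$ are smooth near $0$. When $Y$ is the diagonal, $\phi(0)>0$.
\end{theorem}

This follows from an exact formula which does not need analyticity, see Theorem \ref{thm:main}. The same formula gives the following result for smooth domains.

\begin{theorem}\label{thm:B}
Let $\Omega=\{r<0\}\subset\CC^n$, $n\geq2$, be a smoothly bounded domain of finite type. Suppose that $\Omega$ is convex, or that $n=2$ and $\Omega$ is pseudoconvex. Let $\gamma:[0,1]\to\overline\Omega$ be a smooth curve such that $r\circ\gamma$ has a zero of finite order at $0$. Then there are integers $q\geq1$ and $j_0$ such that
\[
K_\Omega(\gamma(s),\gamma(s))\sim\sum_{j\geq j_0}(c_j+c_j'\log s)\,s^{j/q}\qquad(s\to0^+),
\]
with $c_{j_0}>0$ and $c'_{j_0}=0$.
\end{theorem}

For $n\geq3$, some hypothesis beyond finite type is necessary. Herbort \cite{Her} found a pseudoconvex domain of finite type in $\CC^3$ whose kernel grows like $s^{-3}/|\log s|$ along a normal.

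On the domains of Theorem \ref{thm:B}, the size of the kernel is known from the work of Catlin \cite{Cat89}, Nagel, Rosay, Stein and Wainger \cite{NRSW} and McNeal \cite{McN94}. Its leading term for nontangential approach was found by Boas, Straube and Yu \cite{BSY}. Kamimoto proposed to describe the full singularity by real blowing-up, and did so for complex ellipsoids \cite{Kam1} and for a class of tube domains in $\CC^2$ \cite{Kam2}. He also obtained nontangential expansions on model domains with torus symmetry \cite{Kam3}. These three papers start from explicit formulas for the kernel. Without any symmetry, Hsiao and Savale \cite{HS} proved a complete expansion in $\CC^2$ for transversal approach to a fixed boundary point, and they note that the problem is open in higher dimensions. For the related kernels of semipositive line bundles, Chiang \cite{Chi} recently obtained expansions at points with a quasihomogeneous model, and uniform asymptotics along certain smooth ramification hypersurfaces. To our knowledge, a complete expansion valid for unrestricted approach was not known for general domains of finite type, even in $\CC^2$.

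Our method comes from Couchet and Yuncken \cite[Theorem 1.2]{CY}, who build on \cite{DS,vEY}. They show that a symbol is polyhomogeneous exactly when it extends to a smooth function of one more variable which is homogeneous up to Schwartz errors. One can therefore prove that an expansion exists without constructing its terms. Here the extra variable is a scale $\delta$, and the extension is the Bergman kernel of a piece of $\Omega$ of size $\delta$, dilated to unit size. We show that doubling $\delta$ changes this kernel by a function which is smooth in all the variables, down to $\delta=0$.

Two difficulties do not occur in \cite{CY}. First, the dilations depend on the boundary point and do not form a group. We choose them semialgebraically, and we use the preparation theorem of Lion and Rolin to pass from approximate homogeneity to polyhomogeneity. Second, weak pseudoconvexity is not an open condition. Smooth dependence on the domain must therefore be proved on a closed set of parameters, in the sense of Whitney.

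\subsection{Normal coordinates, functions of Fefferman type and the main theorem.}

Fix integers $n,m\geq2$.

\begin{definition}
A bounded open set $D\subset\CC^n$ with smooth boundary is \emph{of class $\Fm$} in the following two cases.
\begin{enumerate}
\item $n=2$, $D$ is pseudoconvex, and at each boundary point the brackets of length at most $m$ of sections of the complex tangent bundle span the tangent space of $\partial D$.
\item $n\geq3$, $D$ is convex, and at each boundary point a defining function vanishes to order at most $m$ along every complex line through that point.
\end{enumerate}
In both cases we express the pointwise condition by saying that the point has \emph{type at most $m$}. This is an open condition on the $m$-jet of the defining function.
\end{definition}

The domains of Theorem \ref{thm:B} are of class $\Fm$ for some $m$. So are those of Theorem \ref{thm:A}, since a compact real analytic boundary has finite type \cite{DF}.

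Let $\Omega$ be of class $\Fm$, and let $p$ vary in a small compact neighbourhood, in $\partial\Omega$, of a given boundary point. Write $z=(z',z_n)$. Choose an affine unitary map $\Phi_p$ which sends $0$ to $p$ and the positive $\re z_n$ axis to the outer normal. In a fixed ball about $0$ we then have
\begin{equation}\label{eq:graph}
\Phi_p^{-1}(\Omega)=\{\re z_n+h_p(z',\im z_n)<0\},\qquad h_p(0)=0,\quad dh_p(0)=0 .
\end{equation}
If $n\geq3$, the function $h_p$ is convex. If $n=2$, we modify $\Phi_p$ by the usual successive substitutions $z_2\mapsto z_2+c_j(p)z_1^j$, $2\leq j\leq m$, so that $h_p(z_1,0)$ has no harmonic Taylor term of degree at most $m$, see \cite[Section 1]{Cat89}. In both cases $\Phi_p$ is a polynomial automorphism whose Jacobian is a constant of modulus one. We take $\Phi_p$ and $h_p$ smooth in $p$, and analytic in $p$ if $\partial\Omega$ is analytic.

Let $\Pol$ be the space of real polynomials on $\CC^{n-1}$ whose terms have degrees between $2$ and $m$, with no harmonic terms if $n=2$. For a polynomial $a$ we put
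\[
\|a\|=\sup_{|v|\leq1}|a(v)|,\qquad \mu(a)=\min_{|v|=1}\ \sup_{\lambda\in\CC,\,|\lambda|\leq1}|a(\lambda v)| .
\]
We denote by $a_p\in\Pol$ the Taylor polynomial of degree $m$ of $h_p(\cdot,0)$. The point $p$ has type at most $m$ if and only if $\mu(a_p)>0$.

In what follows, \emph{subanalytic} means globally subanalytic. Semialgebraic and subanalytic maps are not assumed to be continuous.

\begin{definition}\label{def:tame}
Let $\sigma$ and $\xi$ be variables in two Euclidean spaces. A function of $(\sigma;\xi)$ is \emph{tame} if it has the form $F(\sigma,g(\xi))$, where $g$ is a bounded subanalytic map and $F$ is a smooth function on the whole of a Euclidean space. A function is \emph{of Fefferman type} if it is a finite sum
\[
\phi(\sigma;\xi)+\sum_i\psi_i(\sigma;\xi)\,\ell_i(\xi)\log\ell_i(\xi),
\]
where $\phi,\psi_i$ are tame and the $\ell_i$ are subanalytic functions with values in $(0,1]$.
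\end{definition}

For $z\in\Omega$ near the boundary, let $p$ be the nearest boundary point and let $d=|z-p|$, so that $z=\Phi_p(0,-d)$.

\begin{theorem}\label{thm:main}
Let $\Omega$ be of class $\Fm$. For every boundary point there exist a neighbourhood $U$, a semialgebraic function $V:\Pol\times\R\times\CC^n\to(0,1]$ and a function $f$ of Fefferman type with the following property. For all $z,w\in U\cap\Omega$, and every decomposition $a_p=a+d\,e$ with $a,e\in\Pol$ and $\|e\|\leq1$, we have
\begin{equation}\label{eq:main}
K_\Omega(z,w)=\frac{f(\sigma;\xi)}{V(\xi)},\qquad \sigma=(p,e),\quad \xi=\big(a,d,\Phi_p^{-1}(w)\big).
\end{equation}
When $z=w$, the numerator lies between two positive constants.
\end{theorem}

\textbf{Remark:} The main case is $e=0$, $a=a_p$. It says that the singular variables $g(\xi)$ and $\ell_i(\xi)$ involve only the $m$-jet of the boundary at $p$, and that the rest of the domain enters smoothly. Allowing $e\neq0$ lets us replace a smooth curve by a polynomial one in the proof of Theorem \ref{thm:B}.

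\subsection{Outline of the paper.}

Section \ref{sec:prelim} contains the preparation theorem and the subelliptic estimates that we need. In Section \ref{sec:vary} we prove that the Bergman kernel depends smoothly on a domain of class $\Fm$. In Section \ref{sec:extend} we introduce the extra variable and prove homogeneity modulo smooth functions. Section \ref{sec:restrict} deduces Theorem \ref{thm:main}, and Section \ref{sec:appl} deduces Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries.}\label{sec:prelim}

\subsection{On subanalytic functions.}

We use the standard properties of semialgebraic and subanalytic maps: definable choice, cell decomposition, and convergent Puiseux expansions in one variable. We also need the preparation theorem of Lion and Rolin \cite[Th\'eor\`eme 1]{LR}; see also \cite[Section 3]{CCMRS}.

\begin{theorem}\label{thm:prep}
Consider finitely many subanalytic functions of $(\xi,t)\in\R^k\times(0,1)$. The set $\R^k\times(0,1)$ is a finite disjoint union of graphs over subsets of $\R^k$ and of cells
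\[
\{(\xi,\,t_0(\xi)\pm y)\ :\ \xi\in\Sigma,\ y_-(\xi)<y<y_+(\xi)\},
\]
with a fixed sign and with $\Sigma$, $t_0$ and $0\leq y_-<y_+$ subanalytic, such that the following holds. For each cell there are an integer $q\geq1$ and a bounded subanalytic map $G$ for which each of the given functions has the form
\begin{equation}\label{eq:prep}
g_0(\xi)\,y^{j/q}\,F\big(G(\xi),u,v\big),\qquad u=(y_-/y)^{1/q},\quad v=(y/y_+)^{1/q}.
\end{equation}
Here $j\in\mathbb Z$, $g_0$ is subanalytic, and $F$ is analytic and nowhere zero near the closure of the range of $(G,u,v)$.
\end{theorem}

\subsection{On subelliptic estimates in families.}

\begin{definition}
Let $\Theta$ be a compact subset of a Euclidean space, and let $\rho_\theta(z)$ be a smooth real function of $(\theta,z)$, for $\theta$ near $\Theta$ and $z\in\CC^n$. The sets $D_\theta=\{\rho_\theta<0\}$, $\theta\in\Theta$, form a \emph{compact family} if they lie in a fixed ball, $d\rho_\theta\neq0$ wherever $\rho_\theta=0$, and each of them is of class $\Fm$.
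\end{definition}

We assume no regularity of $\Theta$, and no pseudoconvexity for $\theta\notin\Theta$.

Let $Q(u,v)=(\db u,\db v)+(\db^*u,\db^*v)$ be the Dirichlet form on the $(0,1)$-forms of $D_\theta$. Let $\Box_\theta$ be the associated operator and $N_\theta$ its inverse, the $\db$-Neumann operator. We write $\|\cdot\|_s$ for Sobolev norms. H\"ormander's estimate $\|u\|_0^2\leq CQ(u,u)$ holds with a constant which depends only on the diameter.

The next lemma is well known for a single domain \cite{Koh,Cat87}. We need it with uniform constants.

\begin{lemma}\label{lem:sub}
For a compact family there are $\epsilon,C>0$ such that $\|u\|_\epsilon^2\leq CQ(u,u)$ for all $\theta\in\Theta$ and all smooth $(0,1)$-forms $u$ on $\overline D_\theta$ in the domain of $\db^*$.
\end{lemma}

\begin{proof}
For $n=2$, Kohn's proof \cite{Koh} gives this. It bounds the complex tangential derivatives of $u$ by integration by parts, and then estimates their brackets. Its constants depend only on finitely many derivatives of $\rho_\theta$ and on lower bounds for $|d\rho_\theta|$ and for the determinant of a spanning set of brackets. These are uniform by compactness.

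Let $n\geq3$, and write $d(z)$ for the distance to $\partial D_\theta$. Suppose that $\overline D_\theta$ contains a disc $\{z+\lambda v:|\lambda|\leq\tau\}$, with $|v|=1$. Since $d$ is concave, $d\leq2d(z)$ on this disc. By compactness, the $m$-jet at $0$ of $\lambda\mapsto\rho_\theta(z+\lambda v)$, constant term included, is bounded away from zero. Taylor's formula gives $c\tau^m\leq d(z)$ for small $\tau$. Since the domains are uniformly bounded, we have in all cases
\begin{equation}\label{eq:disc}
\tau\leq C\,d(z)^{1/m}.
\end{equation}

Fix $z_0\in D_\theta$. Consider the compact set of complex linear forms $l$ such that $\re l(z-z_0)\leq1$ on $D_\theta$, and choose $l_1,\dots,l_n$ in it with $|\det(l_1,\dots,l_n)|$ maximal. By Cramer's rule, every $l$ in this set is a combination of the $l_j$ with coefficients of modulus at most one. Given a unit vector $v$, take for $l$ a supporting form at the boundary point of $z_0+\CC v$ nearest to $z_0$. Then \eqref{eq:disc} gives $\sum_j|l_j(v)|\geq|l(v)|\geq c\,d(z_0)^{-1/m}$. Put
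\[
f_j(z)=\frac{2}{2-l_j(z-z_0)},\qquad \varphi_{z_0}=\sum_{j=1}^n\big(\log|f_j|+|f_j|^2\big).
\]
The function $\varphi_{z_0}$ is smooth and plurisubharmonic on $\overline D_\theta$, and $\varphi_{z_0}(z_0)=n$. Since $|f_j|\leq2$, it is at most $5n$. Where $\varphi_{z_0}\geq0$, all the $|f_j|$ are bounded below, so its complex Hessian $\frac14\sum|f_j|^4|l_j(v)|^2$ is at least $c\,d(z_0)^{-2/m}|v|^2$.

Cover the shell $\{\eta/2\leq d\leq\eta\}$ by finitely many sets $\{\varphi_{z_0}>1\}$, with $z_0$ in the shell. Let $\varphi$ be a regularised maximum of these functions and $0$, which ignores any argument lying $1/2$ or more below the largest. Then $\varphi$ is smooth and plurisubharmonic, $0\leq\varphi\leq5n+1$, and its Hessian is at least $c\eta^{-2/m}$ on the shell. For such a function, the weighted Morrey--Kohn--H\"ormander inequality gives $\int\sum\varphi_{j\bar k}u_j\bar u_k\leq CQ(u,u)$ with $C$ depending only on $n$, see \cite[Section 2]{BS}. Summing over dyadic $\eta$, we obtain
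\[
\|d^{-\epsilon}u\|_0^2\leq CQ(u,u),\qquad \epsilon=1/(2m).
\]
We finish as in Straube \cite{Str}. Interior ellipticity on Whitney cubes gives $\|d^{1-\epsilon}\nabla u\|_0^2\leq C(Q(u,u)+\|d^{-\epsilon}u\|_0^2)$, and $\|u\|_\epsilon\leq C(\|d^{1-\epsilon}\nabla u\|_0+\|u\|_0)$ holds uniformly on uniformly Lipschitz domains.
\end{proof}

Write $\chi\prec\chi'$ for smooth functions such that $\chi'=1$ near $\supp\chi$. By Kohn and Nirenberg \cite{KN}, a subelliptic estimate implies that $N_\theta$ preserves smoothness up to the boundary and that
\begin{equation}\label{eq:KN}
\|\chi N_\theta f\|_s\leq C\big(\|\chi'f\|_s+\|f\|_0\big),\qquad s\in\N,\quad\chi\prec\chi'.
\end{equation}
This inequality is proved by commuting derivatives through $Q$. Its constant depends only on $s$, on the constants in the subelliptic estimate, and on finitely many derivatives of the cut-off functions and boundary charts. By Lemma \ref{lem:sub}, it is uniform in a compact family.

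\section{Varying a domain of finite type.}\label{sec:vary}

A function on a subset of a Euclidean space is called \emph{smooth} if it is locally the restriction of a smooth function. On a compact subset, it is then the restriction of one globally defined smooth function. Our goal in this section is the following.

\begin{theorem}\label{thm:vary}
Let $(D_\theta)_{\theta\in\Theta}$ be a compact family.
\begin{enumerate}
\item The function $K_{D_\theta}(z,w)$ extends smoothly to the set of all $(\theta,z,w)$ with $\theta\in\Theta$ and $z,w\in\overline D_\theta$, except those with $z=w\in\partial D_\theta$.
\item Let $(D'_\theta)_{\theta\in\Theta}$ be another compact family, and $O$ an open ball with $D_\theta\cap O=D'_\theta\cap O$ for all $\theta\in\Theta$. Then $K_{D_\theta}-K_{D'_\theta}$ extends smoothly to the set of all $(\theta,z,w)$ with $\theta\in\Theta$ and $z,w\in\overline D_\theta\cap O$.
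\end{enumerate}
\end{theorem}

\textbf{Remark:} For a single domain, the first point is Kerzman's theorem \cite{Ker,Bel} and the second is the localisation principle, see \cite{Fef,HHL}. Dependence on parameters under strong pseudoconvexity is studied in \cite{Ham,GK}. Here we cannot differentiate with respect to $\theta$, so we construct formal derivatives and apply Whitney's extension theorem.

\subsection{Controlled sets of operators.}

Fix a smoothly bounded open set $D$. We consider linear operators between finite direct sums of copies of $C^\infty(\overline D)$ and $C^\infty(\partial D)$.

\begin{definition}
A set $\mathcal T$ of such operators is \emph{controlled} if there is $k\in\N$ such that, for all $s\in\N$ and all $\chi\prec\chi'$ in $C^\infty(\overline D)$,
\[
\|\chi Tf\|_s\leq C_{s,\chi,\chi'}\big(\|\chi'f\|_{s+k}+\|f\|_k\big)\qquad\text{for all }T\in\mathcal T\text{ and all }f .
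\]
\end{definition}

The case $\chi=\chi'=1$ is included. Inserting an intermediate cut-off function shows that products of controlled sets are controlled, and so are sums. Differential operators with coefficients bounded in $C^\infty$ form controlled sets. Restriction to $\partial D$ is controlled, and so is harmonic extension from $\partial D$, by local elliptic regularity.

\begin{lemma}\label{lem:kernel}
Let $\mathcal T$ be a controlled set of operators on $C^\infty(\overline D)^n$ which are symmetric for the $L^2$ product. Their Schwartz kernels are smooth on $\{(x,y)\in\overline D\times\overline D:x\neq y\}$. Each derivative is locally bounded there, uniformly in $T\in\mathcal T$.
\end{lemma}

\begin{proof}
We omit the matrix indices. Let $x_0\neq y_0$ be points of $\overline D$, with small neighbourhoods $O,O'$ whose closures are disjoint. For $g\in C_c^\infty(O'\cap D)$ and every $s$, we have $\|Tg\|_{C^s(O\cap D)}\leq C_s\|g\|_k$. The same holds with $O$ and $O'$ exchanged.

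Fix a large integer $M$. Choose $\varphi\in C_c^\infty(\R^{2n})$ with integral one and vanishing moments of orders $1$ to $M$. We take its support in a small open cone pointing into $D$, so that $\varphi_{i,x}=2^{2ni}\varphi(2^i(\cdot-x))$ is supported in $O\cap D$ for all $i\geq0$ and all $x\in\overline D$ near $x_0$. Put $\Delta_{0,x}=\varphi_{0,x}$ and $\Delta_{i,x}=\varphi_{i,x}-\varphi_{i-1,x}$, and define $\Delta'_{j,y}$ near $y_0$ in the same way. Taylor's formula and scaling give
\[
|\partial_x^\alpha(h,\Delta_{i,x})|\leq C2^{-iM}\|h\|_{C^{M+|\alpha|}(O\cap D)},\qquad
\|\partial_y^\beta\Delta'_{j,y}\|_k\leq C2^{j(n+k+|\beta|)} .
\]
Hence, for $|\alpha|,|\beta|\leq s$,
\[
\big|\partial_x^\alpha\partial_y^\beta(T\Delta'_{j,y},\Delta_{i,x})\big|\leq C\,2^{-\max(i,j)(M-n-k-s)} .
\]
This is immediate for $i\geq j$, and follows from the symmetry of $T$ for $j\geq i$. If $M>n+k+s$, the sum over $i,j$ converges in $C^s$ up to the boundary, uniformly in $T$. Its square partial sums are mollifications of the kernel of $T$, so the sum is that kernel.
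\end{proof}

\subsection{Smoothness of the Neumann kernel.}

\begin{proposition}\label{prop:N}
For a compact family, the kernel $N_\theta(x,y)$ is smooth on the set of all $(\theta,x,y)$ with $\theta\in\Theta$, $x,y\in\overline D_\theta$ and $x\neq y$.
\end{proposition}

\begin{proof}
The statement is local in $\theta$. Fix $\theta_0\in\Theta$ and a small closed ball $\mathcal B$ about it, replace $\Theta$ by $\Theta\cap\mathcal B$, and put $D=D_{\theta_0}$. For every $\theta\in\mathcal B$, the inequality $\rho_\theta<0$ defines a smoothly bounded set $D_\theta$ in a neighbourhood of $\overline D$. There are diffeomorphisms $\Psi_\theta$ of $\CC^n$, smooth in $\theta\in\mathcal B$, with $\Psi_\theta(D)=D_\theta$. We normalise $\rho=\rho_\theta$ so that $|\db\rho|=1$ on $\partial D_\theta$.

\emph{Step 1: the boundary problem.} Let $\iota$ be the pointwise adjoint of $\db\rho\wedge\cdot\,$. For a $(0,1)$-form $u$ put
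\[
\widetilde Bu=\iota\db u+(\iota u)\db\rho,\qquad B_\theta u=\widetilde Bu|_{\partial D_\theta}.
\]
The two terms are orthogonal, so $B_\theta u=0$ is equivalent to the two $\db$-Neumann conditions. Given a smooth $(0,1)$-form $g$ on $\overline D_\theta$, put $u_1=(\iota g)\db\rho$ and $g_1=g-\widetilde Bu_1$. On the boundary we have $\iota g_1=0$, and therefore $\widetilde B(\rho g_1)=g_1$. Thus $R_\theta g=u_1+\rho g_1$ defines a differential operator with $B_\theta R_\theta g=g|_{\partial D_\theta}$.

We transport everything to $D$ by applying the unitary map $u\mapsto|\det d\Psi_\theta|^{1/2}u\circ\Psi_\theta$ to each coefficient, and we keep the same notation. Then
\[
P_\theta=(\Box_\theta,B_\theta):C^\infty(\overline D)^n\to C^\infty(\overline D)^n\oplus C^\infty(\partial D)^n
\]
has coefficients which are smooth in $\theta\in\mathcal B$. For $\theta\in\Theta$ it is bijective. If $H$ denotes harmonic extension on $D$, its inverse is
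\[
S_\theta(f,g)=R_\theta Hg+N_\theta(f-\Box_\theta R_\theta Hg).
\]
By \eqref{eq:KN}, the set $\{S_\theta:\theta\in\Theta\}$ is controlled.

\emph{Step 2: formal derivatives.} For $\theta\in\Theta$, let $\widehat P_\theta(\eta)$ be the Taylor series of $P_{\theta+\eta}$. It has a two-sided formal inverse
\[
\widehat S_\theta(\eta)=\sum_\alpha S_\theta^{(\alpha)}\frac{\eta^\alpha}{\alpha!}.
\]
Each coefficient is a finite sum of products of $S_\theta$ and derivatives of $P_\theta$, so it ranges in a controlled set.

Fix $k\in\N$ and $\theta\in\Theta$. For $\theta'\in\mathcal B$ put
\[
T(\theta')=\sum_{|\alpha|\leq k}S_\theta^{(\alpha)}\frac{(\theta'-\theta)^\alpha}{\alpha!},\qquad E(\theta')=P_{\theta'}T(\theta')-I .
\]
Expand the coefficients of $P_{\theta'}$ about $\theta$ by Taylor's formula. The terms of degree at most $k$ in $E$ cancel. Hence $\partial^\alpha E(\theta')=O(|\theta'-\theta|^{k+1-|\alpha|})$ for $|\alpha|\leq k$, in the sense that the quotients form a controlled set as $\theta\neq\theta'$ vary. Now let $\theta'\in\Theta$. We have the identity of formal series
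\[
T(\theta'+\eta)-\widehat S_{\theta'}(\eta)=\widehat S_{\theta'}(\eta)\sum_\alpha\partial^\alpha E(\theta')\frac{\eta^\alpha}{\alpha!}.
\]
Comparing coefficients gives, in the same sense,
\begin{equation}\label{eq:whitney}
S_{\theta'}^{(\alpha)}-\sum_{|\beta|\leq k-|\alpha|}S_\theta^{(\alpha+\beta)}\frac{(\theta'-\theta)^\beta}{\beta!}=O\big(|\theta'-\theta|^{k+1-|\alpha|}\big),\qquad\theta,\theta'\in\Theta .
\end{equation}
The same relations hold for the operators $N^{(\alpha)}_\theta f=S_\theta^{(\alpha)}(f,0)$, and $N_\theta^{(0)}=N_\theta$.

\emph{Step 3: symmetry.} For all $\theta\in\mathcal B$ and all smooth $u,v$, Green's formula has the form
\[
(\Box_\theta u,v)-(u,\Box_\theta v)=(B_\theta u,\Gamma_\theta v)_{\partial D}-(\Gamma_\theta u,B_\theta v)_{\partial D},
\]
where $\Gamma_\theta$ is a differential boundary operator which is smooth in $\theta$. This identity does not involve pseudoconvexity. It therefore holds for the Taylor series at any $\theta\in\Theta$, with $u$ and $v$ formal series in the real variable $\eta$. Take $u=\widehat S_\theta(\eta)(f,0)$ and $v=\widehat S_\theta(\eta)(g,0)$. The right side vanishes, and we get $(f,v)=(u,g)$. So every $N_\theta^{(\alpha)}$ is symmetric.

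\emph{Step 4: extension.} Lemma \ref{lem:kernel} now applies to the $N_\theta^{(\alpha)}$ and to their normalised remainders in \eqref{eq:whitney}. So the kernels $N_\theta^{(\alpha)}(x,y)$ are bounded, and satisfy \eqref{eq:whitney}, in every $C^s$ norm near any pair of distinct points of $\overline D$. Combining this with Taylor's formula in $(x,y)$, we see that the functions $\partial_{x,y}^\beta N_\theta^{(\alpha)}(x,y)$ satisfy Whitney's compatibility conditions of all orders. By Whitney's theorem \cite{Whi}, $N_\theta(x,y)$ is locally the restriction of a smooth function. This property is preserved when we undo the transport by $\Psi_\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vary}.}

\begin{proof}
By Kohn's formula, the Bergman projection is $I-\db^*N_\theta\db$. So off the diagonal, $K_{D_\theta}$ is a fixed linear combination of second derivatives of the entries of $N_\theta(x,y)$, and Proposition \ref{prop:N} applies. Near an interior point of the diagonal, $K_{D_\theta}(z,w)$ is the mean of $K_{D_\theta}(z+v,w)$ over a small fixed sphere of vectors $v$. This proves the first point.

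For the second point, let $O_1\Subset O$ be a smaller ball, and let $\chi\in C_c^\infty(O)$ be real and equal to $1$ near $\overline O_1$. For smooth forms $f,g$ with compact support in $D_\theta\cap O_1$, put $u=N_\theta f$ and $v=N'_\theta g$. The forms $\chi u$ and $\chi v$ belong to the domain of $Q$ on both open sets. Therefore
\[
\big((N_\theta-N'_\theta)f,g\big)=(\chi u,g)-(f,\chi v)=Q(\chi u,v)-Q(u,\chi v).
\]
On the right, the terms in which $\chi$ is not differentiated cancel. The remaining terms involve $u$, $v$ and their first derivatives only on $\supp d\chi$, which is disjoint from $\overline O_1$. By Proposition \ref{prop:N}, the kernel of $N_\theta-N'_\theta$ on $(D_\theta\cap O_1)^2$ thus has the form $\int_{D_\theta}F(\theta,z,w,x)\,dx$, with $F$ smooth on the whole space. The substitution $x=\Psi_\theta(x')$ shows that this integral is smooth in $(\theta,z,w)$. Finally we apply Kohn's formula on both open sets, and the identity operators cancel.
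\end{proof}

\section{Extending the Bergman kernel to all scales.}\label{sec:extend}

We return to the domain $\Omega$ and the coordinates \eqref{eq:graph}. Rescaling to a compact family of domains is the method by which size estimates were obtained in \cite{NRSW,McN94}. We need in addition that the rescaled domain be a smooth function of bounded semialgebraic parameters.

\subsection{Construction of the dilations.}

Write $|A|$ for the operator norm of a complex matrix. Restricting to a line which $A$ stretches the most, and using the equivalence of norms on polynomials in $\lambda,\bar\lambda$, we get
\begin{equation}\label{eq:stretch}
\|a\circ A\|\geq c\,\mu(a)\min(|A|^2,|A|^m),\qquad a\in\Pol .
\end{equation}
So if $\mu(a)>0$ and $\delta>0$, the set of matrices $A$ of size $n-1$ with $\|a\circ A\|\leq\delta$ is compact. By definable choice, there is a semialgebraic map $A(a,\delta)$ which selects an element of this set with $|\det A|$ maximal. This plays the role of McNeal's extremal basis. We put
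\[
M_\delta(\zeta',\zeta_n)=\big(A(a,\delta)\zeta',\delta\zeta_n\big),\qquad J(\delta)=|\det M_\delta|^2 .
\]
By maximality, $|\det A(a,\delta)|$ is nondecreasing in $\delta$. Hence
\begin{equation}\label{eq:J}
J(\delta')\leq(\delta'/\delta)^2J(\delta)\qquad\text{for }\delta'\leq\delta .
\end{equation}

Let $\delta_0>0$ be a small constant. We call $(p,a,\delta)$ \emph{admissible} if $a\in\Pol$, $0<\delta\leq\delta_0$ and $\|a-a_p\|\leq\delta$.

\begin{lemma}\label{lem:dil}
If $\delta_0$ is small enough, the following hold uniformly for admissible $(p,a,\delta)$, with $A=A(a,\delta)$.
\begin{enumerate}
\item $|A|\leq C\delta^{1/m}$ and $|\det A|\geq c\,\delta^{(n-1)/2}$.
\item The polynomial $b=\delta^{-1}a_p\circ A\in\Pol$ satisfies $\|b\|\leq2$ and $\mu(b)\geq c$.
\item $|M_\delta^{-1}M_{\delta'}|\leq C$ for $0<\delta'\leq2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mu(a_p)$ is bounded below, so is $\mu(a)$. The first point follows from \eqref{eq:stretch} and from the fact that $c\,\delta^{1/2}I$ satisfies the constraint.

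Put $\tilde b=\delta^{-1}a\circ A$. Then $\|\tilde b\|\leq1$ and $\|b-\tilde b\|\leq C|A|^2$, which gives $\|b\|\leq2$. Suppose that, for every choice of $\delta_0$, $\min(\mu(b),\mu(\tilde b))$ is not bounded below. Then there is an admissible sequence with $\delta\to0$ along which $b$ and $\tilde b$ converge to a polynomial $b_0$ vanishing on a line $\CC v$. We claim that there is a matrix $L$ with
\[
|\det L|>1,\qquad\|b_0\circ L\|<1 .
\]
If $n=2$, this is clear because $b_0=0$. Let $n\geq3$. Since $\delta^{-1}|A|^{m+1}\to0$, the polynomial $b_0$ is the locally uniform limit on $\CC^{n-1}$ of the nonnegative convex functions $\delta^{-1}h_p(A\zeta',0)$. A convex function which vanishes on $\CC v$ is invariant under translations by $\CC v$. Let $L$ be $2^n$ on $\CC v$ and $1/2$ on its orthogonal complement. Then $\det L=4$ and $0\leq b_0(L\zeta')=b_0(\zeta'/2)\leq b_0(\zeta')/2$, which proves the claim. Far along the sequence we then have $\|a\circ AL\|<\delta$. This contradicts the maximality of $|\det A|$, so $\mu(b)$ and $\mu(\tilde b)$ are both bounded below.

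Finally, $L=A^{-1}A(a,\delta')$ satisfies $\|\tilde b\circ L\|\leq2$. So \eqref{eq:stretch} gives the third point.
\end{proof}

\subsection{Construction of a compact family.}

In the coordinates $\zeta=M_\delta^{-1}\Phi_p^{-1}(z)$, the domain $\Omega$ is defined in the unit ball by $\re\zeta_n+\delta^{-1}h_p(A\zeta',\delta\im\zeta_n)$. By Taylor's formula,
\[
h_p(z',y)=a_p(z')+\sum_{|\nu|=m+1}(z')^\nu h_\nu(p,z')+y\,h_0(p,z',y),\qquad h_0(p,0,0)=0,
\]
where the $(z')^\nu$ are monomials in the real coordinates of $z'$. We extend $h_\nu$ and $h_0$ to smooth functions on the whole space. The polynomials $q_\nu(\zeta')=\delta^{-1}(A\zeta')^\nu$ are bounded, by Lemma \ref{lem:dil}. So the parameter
\begin{equation}\label{eq:theta}
\theta=\theta(p,a,\delta)=\big(p,\ b,\ A,\ \delta,\ (q_\nu)\big)
\end{equation}
is bounded, and the rescaled defining function is
\[
r_\theta(\zeta)=\re\zeta_n+b(\zeta')+\sum_\nu q_\nu(\zeta')h_\nu(p,A\zeta')+(\im\zeta_n)\,h_0(p,A\zeta',\delta\im\zeta_n).
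\]
If we regard the components of $\theta$ as independent variables, this expression is smooth in $(\theta,\zeta)$.

Let $\Theta$ be the closure of the set of parameters \eqref{eq:theta} of admissible triples. By passing to the limit, we have the following properties in the unit ball, for all $\theta\in\Theta$.
\begin{itemize}
\item $r_\theta-\re\zeta_n$ vanishes to second order at $0$ and does not depend on $\re\zeta_n$.
\item The level sets of $r_\theta$, which are translates of one graph, are pseudoconvex. If $n\geq3$, then $r_\theta$ is convex.
\item The origin has type at most $m$, because $\mu(b)\geq c$.
\end{itemize}
We now close up these pieces of boundary. The construction is a standard one, see \cite{Bel}, which we carry out with parameters.

\begin{lemma}\label{lem:cap}
There are $\varepsilon\in(0,1)$ and a compact family $(D_\theta)_{\theta\in\Theta}$ such that $D_\theta$ coincides with $\{r_\theta<0\}$ in the ball $|\zeta|<\varepsilon$.
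\end{lemma}

\begin{proof}
Choose $\varepsilon$ small and then $\Lambda\geq\varepsilon^{-2}$ large. Define $\kappa(\varepsilon^2+y)=\exp(\Lambda y-1/y)$ for $y>0$, and $\kappa=0$ elsewhere. A direct computation gives $\kappa'\geq\Lambda\kappa$ and $\kappa''\geq\Lambda\kappa'$. Put
\[
\rho_\theta(\zeta)=\chi(\zeta)r_\theta(\zeta)+\kappa(|\zeta|^2),
\]
where $\chi$ is a cut-off function supported in the unit ball and equal to $1$ for $|\zeta|\leq1/2$. For $\Lambda$ large, $\rho_\theta>0$ when $|\zeta|\geq2\varepsilon$.

Suppose that $\rho_\theta$ and its gradient both vanish at $\zeta$. Then $2|\zeta|\kappa'=|\nabla r_\theta|\geq1/2$, so $|\zeta|>\varepsilon$ and $\kappa'\geq1/(8\varepsilon)$. We have $\zeta\cdot\nabla r_\theta=r_\theta+O(|\zeta|^2)$ and $r_\theta=-\kappa\geq-|\zeta|^2\kappa'$. Hence
\[
0=\zeta\cdot\nabla\rho_\theta\geq|\zeta|^2(\kappa'-C),
\]
which is false for small $\varepsilon$. So $D_\theta=\{\rho_\theta<0\}$ has smooth boundary.

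Since the level sets of $r_\theta$ are pseudoconvex, its complex Hessian at a vector $v$ is at least $-C|v|\,|\partial r_\theta(v)|$. If $\partial\rho_\theta(v)=0$, then $|\partial r_\theta(v)|=\kappa'|\langle v,\zeta\rangle|$. So for $\Lambda$ large the Levi form of $\rho_\theta$ is at least
\[
\kappa'|v|^2+\kappa''|\langle v,\zeta\rangle|^2-C\kappa'|v|\,|\langle v,\zeta\rangle|\geq\tfrac12\kappa'|v|^2 .
\]
Thus $D_\theta$ is pseudoconvex, and its boundary points with $|\zeta|>\varepsilon$ have type $2$. At the other boundary points, $\rho_\theta$ and $r_\theta$ have the same Taylor series. These points have type at most $m$ for small $\varepsilon$, because this condition is open and $\Theta$ is compact. If $n\geq3$, then $\rho_\theta$ is convex for $|\zeta|\leq1/2$, so $D_\theta$ is convex.
\end{proof}

\subsection{Homogeneity modulo smooth functions.}

For fixed $(p,a)$ we write $\theta(\delta)=\theta(p,a,\delta)$ and $\Omega_\delta=\Phi_p(M_\delta D_{\theta(\delta)})$. For $z,w\in\Omega$ we put
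\[
Z(\delta)=M_\delta^{-1}\Phi_p^{-1}(z),\qquad W(\delta)=M_\delta^{-1}\Phi_p^{-1}(w).
\]
If $z,w\in\Omega_\delta$, the transformation rule for the Bergman kernel gives
\begin{equation}\label{eq:k}
k(\delta):=K_{\Omega_\delta}(z,w)=J(\delta)^{-1}K_{D_{\theta(\delta)}}\big(Z(\delta),W(\delta)\big).
\end{equation}
The function $K_{D_\theta}$ is our counterpart of the extension $u$ of \cite{CY}. The next proposition says that it is homogeneous modulo smooth functions, and that at the top scale it agrees with $K_\Omega$ modulo a smooth function.

\begin{proposition}\label{prop:hom}
There are $\varepsilon_1\in(0,\varepsilon)$ and globally defined smooth functions $E_1,E_2$ such that the following holds. If $(p,a,\delta)$ is admissible and $z,w\in\Omega$ satisfy $|Z(\delta)|,|W(\delta)|\leq\varepsilon_1$, then
\begin{align}
k(2\delta)-k(\delta)&=J(\delta)^{-1}E_1\big(\theta(\delta),\theta(2\delta),M_\delta^{-1}M_{2\delta},Z(\delta),W(\delta)\big)&&\text{if }\delta\leq\delta_0/2,\label{eq:E1}\\
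K_\Omega(z,w)-k(\delta)&=J(\delta)^{-1}E_2\big(\theta(\delta),Z(\delta),W(\delta)\big)&&\text{if }\delta\geq\delta_0/2.\label{eq:E2}
\end{align}
\end{proposition}

\begin{proof}
Let $\Theta_1$ be the closure of the set of triples $(\theta,\theta',L)=(\theta(\delta),\theta(2\delta),M_\delta^{-1}M_{2\delta})$, for admissible $(p,a,\delta)$ with $\delta\leq\delta_0/2$. By Lemma \ref{lem:dil}, $L$ and $L^{-1}$ are bounded. So $D_\theta$ and $LD_{\theta'}$ are two compact families over $\Theta_1$. Choose $\varepsilon_1$ such that $2\varepsilon_1\max(1,|L^{-1}|)\leq\varepsilon$ on $\Theta_1$. The identity $r_\theta(\zeta)=2r_{\theta'}(L^{-1}\zeta)$ for $|\zeta|<2\varepsilon_1$ holds by construction, and extends to $\Theta_1$ by continuity. So the two families coincide in this ball. By the second point of Theorem \ref{thm:vary}, $K_{LD_{\theta'}}-K_{D_\theta}$ is the restriction of a smooth function $E_1$ when both points have norm at most $\varepsilon_1$. Since $\Omega_{2\delta}=\Phi_p(M_\delta LD_{\theta'})$, this is \eqref{eq:E1}.

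For $\delta\geq\delta_0/2$, the matrices $M_\delta^{-1}$ are bounded. Over the closure of the corresponding parameters, $M_\delta^{-1}\Phi_p^{-1}(\Omega)$ is therefore a compact family. It coincides with $D_\theta$ for $|\zeta|<\varepsilon$, and the same argument gives \eqref{eq:E2}.
\end{proof}

\section{Recovering the Bergman kernel from its extension.}\label{sec:restrict}

\subsection{Integrals of tame functions.}

The following lemma is the simplest case of the singular asymptotics lemma of Br\"uning and Seeley \cite{BrS}. It is the only source of logarithms in this paper.

\begin{lemma}\label{lem:log}
Let $H(x,u,v)$ be smooth, where $x$ is a Euclidean parameter. There are smooth functions $\phi,\psi$ such that, for $0\leq\ell\leq1$,
\[
\int_\ell^1H(x,\ell/v,v)\,dv=\phi(x,\ell)+\psi(x,\ell)\,\ell\log\ell .
\]
\end{lemma}

\begin{proof}
We omit $x$, on which everything depends smoothly. We can write $H(u,v)=g_0(v)+uf_0(u)+uvH_1(u,v)$ with smooth $g_0,f_0,H_1$. By iteration,
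\[
H(u,v)=\sum_{j<k}(uv)^j\big(g_j(v)+uf_j(u)\big)+(uv)^kH_k(u,v).
\]
On the path of integration $uv=\ell$. The term with $g_j$ gives a smooth function of $\ell$. The term with $f_j$ gives $\ell^{j+1}\int_\ell^1f_j(u)\,du/u$, which is a smooth function minus $f_j(0)\ell^{j+1}\log\ell$. The last term gives $\ell^k$ times a function whose derivatives $(\ell\partial_\ell)^i$ are all bounded, so it is of class $C^{k-1}$ on $[0,1]$. By Borel's lemma, choose $\psi$ with Taylor series $-\sum f_j(0)\ell^j$ at $\ell=0$. Then the integral minus $\psi\,\ell\log\ell$ is of class $C^{k-1}$ for every $k$, and we take for $\phi$ a smooth extension of it. The case $\ell=0$ follows by dominated convergence.
\end{proof}

For subanalytic integrands, the next result is essentially due to Lion and Rolin \cite{LR2}. We follow their strategy, with Lemma \ref{lem:log} in place of convergent series.

\begin{proposition}\label{prop:int}
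Let $F$ be smooth and let $g(\xi,t)$ be a bounded subanalytic map. Then $\int_0^1F(\sigma,g(\xi,t))\,dt$ is of Fefferman type.
\end{proposition}

\begin{proof}
Functions of Fefferman type are stable under sums and under multiplication by the indicator function of a subanalytic set of values of $\xi$. Apply Theorem \ref{thm:prep} to the components of $g$. It suffices to integrate over one cell, and we may subdivide its base $\Sigma$.

Consider a component of $g$, written as in \eqref{eq:prep}. Its last factor is bounded away from zero, so $g_0y^{j/q}$ is bounded. If $j\geq0$, we write this as $(g_0y_+^{j/q})v^j$, and the coefficient is bounded, as we see by letting $y\to y_+$. If $j<0$, we write it as $(g_0y_-^{j/q})u^{-j}$ and let $y\to y_-$; in this case $g_0=0$ wherever $y_-=0$. After adding these coefficients to $G$, we have on the cell
\[
F(\sigma,g(\xi,t))=H(\sigma,G(\xi),u,v),\qquad H\text{ smooth}.
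\]

Note that $y_+-y_-\leq1$. On the part of $\Sigma$ where $y_+\leq2y_-$, substitute $y=y_-+s(y_+-y_-)$. Then $u$ and $v$ are smooth functions of $s\in[0,1]$ and of $y_-/y_+\in[1/2,1]$, so the integral is tame. On the rest of $\Sigma$ we have $y_+\leq2$. With $\ell=(y_-/y_+)^{1/q}$, the integral equals
\[
q\,y_+\int_\ell^1H(\sigma,G(\xi),\ell/v,v)\,v^{q-1}\,dv,
\]
and Lemma \ref{lem:log} applies. Where $\ell=0$ the term $\ell\log\ell$ vanishes, and we replace $\ell$ by $1$ in that term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}

\begin{proof}
Let $z,w,\sigma,\xi$ be as in the statement. Since $\|a-a_p\|\leq d$, the triple $(p,a,\delta)$ is admissible for all $\delta\in[d,\delta_0]$. The points $Z(\delta)=(0,-d/\delta)$ and $W(\delta)$ are semialgebraic functions of $(\xi,\delta)$.

\emph{Step 1: the smallest scale.} Put $s(\delta)=|Z(\delta)|+|W(\delta)|$. Since $s(d)\geq1$, we may define
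\[
\delta_*=\sup\{\delta\in[d,\delta_0]:s(\delta)\geq\varepsilon_1\},\qquad V=J(\delta_*).
\]
Both are semialgebraic functions of $\xi$, and $V\leq1$ because $\delta_0$ is small. We extend $V$ by $1$ to the values of $\xi$ where it is undefined or exceeds $1$. The matrices $M_\delta^{-1}$ are bounded for $\delta\geq\delta_0/4$, so $\delta_*\leq\delta_0/4$ if $U$ is small. Proposition \ref{prop:hom} applies for all $\delta\in(\delta_*,\delta_0]$.

If $\delta_*<\delta<2\delta_*$, there is $\delta'\in(\delta/2,\delta_*]$ with $\delta'\geq d$ and $s(\delta')\geq\varepsilon_1$. Lemma \ref{lem:dil} then gives $s(\delta)\geq c$. A point $(0,-x)$ with $0\leq x\leq\varepsilon_1$ lies on $\partial D_\theta$ only if $x=0$. So for these $\delta$, the triples $(\theta(\delta),Z(\delta),W(\delta))$ stay in a compact set which avoids $\{Z=W\in\partial D_\theta\}$. By \eqref{eq:k} and the first point of Theorem \ref{thm:vary}, there is a smooth function $E_0$ with
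\begin{equation}\label{eq:E0}
k(\delta)=J(\delta)^{-1}E_0\big(\theta(\delta),Z(\delta),W(\delta)\big),\qquad\delta_*<\delta<2\delta_* .
\end{equation}

\emph{Step 2: integration over the scales.} A change of variable in the middle integral shows that
\[
(\log2)\,K_\Omega(z,w)=\int_{\delta_*}^{2\delta_*}k(\delta)\frac{d\delta}\delta+\int_{\delta_*}^{\delta_0/2}\big(k(2\delta)-k(\delta)\big)\frac{d\delta}\delta+\int_{\delta_0/2}^{\delta_0}\big(K_\Omega(z,w)-k(\delta)\big)\frac{d\delta}\delta .
\]
This does not require $k$ to be continuous. Insert \eqref{eq:E0}, \eqref{eq:E1} and \eqref{eq:E2}, and substitute $\delta=\delta_*/t$. We obtain
\begin{equation}\label{eq:average}
V K_\Omega(z,w)=\frac1{\log2}\int_0^1\frac{V}{tJ(\delta)}\Big(\mathbf 1_{\{\delta<2\delta_*\}}E_0+\mathbf 1_{\{\delta<\delta_0/2\}}E_1+\mathbf 1_{\{\delta_0/2<\delta<\delta_0\}}E_2\Big)\,dt .
\end{equation}
By \eqref{eq:J}, the semialgebraic factor $V/(tJ(\delta))$ is at most $t$. The indicator functions are semialgebraic in $(\xi,t)$. All the arguments of $E_0,E_1,E_2$ are bounded semialgebraic functions of $(\xi,t)$, except for the components $p$ and $b$ of $\theta(\delta)$ and $\theta(2\delta)$. The point $p$ is part of $\sigma$, and
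\[
b=\delta^{-1}a\circ A+(d/\delta)\,e\circ A
\]
is a polynomial in $e$ and in the bounded semialgebraic quantities $\delta^{-1}a\circ A$, $d/\delta$ and $A$.

These bounds hold at every $(\xi,t)$ at which the function in question is used in \eqref{eq:average}. We redefine each semialgebraic function to be $0$ wherever it is undefined or exceeds its bound. The integrand of \eqref{eq:average} then has the form $F(\sigma,g(\xi,t))$, with $F$ smooth and $g$ bounded and semialgebraic. Proposition \ref{prop:int} gives \eqref{eq:main}.

\emph{Step 3: the bounds on the diagonal.} The upper bound is clear from \eqref{eq:average}. Let $z=w$, so that $\delta_*=2d/\varepsilon_1$, and let $\delta\in(\delta_*,\delta_0]$. Sum \eqref{eq:E1} over $\delta,2\delta,4\delta,\dots$ until \eqref{eq:E2} applies. By \eqref{eq:J} this gives
\[
|K_\Omega(z,z)-k(\delta)|\leq C/J(\delta).
\]
The slice $D_\theta\cap\{\zeta'=0\}$ lies outside a disc of fixed radius which is tangent to it at $0$. So its Bergman kernel at $-x$ is at least $c/x^2$. By the Ohsawa--Takegoshi theorem \cite{OT}, whose constant depends only on $n$ and the diameter, the same bound holds for $K_{D_\theta}$ at $(0,-x)$. Therefore
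\[
J(\delta)K_\Omega(z,z)\geq c\,(\delta/d)^2-C .
\]
Take $\delta=2^j\delta_*$, with a fixed $j\geq1$ so large that the right side is at least $1$, and shrink $U$ so that $\delta\leq\delta_0$. By the third point of Lemma \ref{lem:dil}, $J(\delta)\leq CV$. Hence $VK_\Omega(z,z)\geq c$.
\end{proof}

\section{Application to curves and to real analytic domains.}\label{sec:appl}

\subsection{Expansion along a curve.}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For small $s$, the point $p(s)$ and the distance $d(s)$ attached to $z=\gamma(s)$ are smooth in $s$, and $d$ has a zero of finite order $k$ at $0$. The form of the expansion is invariant under smooth changes of the parameter, so we may assume that $d(s)=s^k$. Let $a(s)$ be the Taylor polynomial of degree $k$ of $s\mapsto a_{p(s)}$. Then $e(s)=s^{-k}(a_{p(s)}-a(s))$ is smooth and tends to $0$. We apply Theorem \ref{thm:main} with
\[
\sigma(s)=(p(s),e(s)),\qquad\xi(s)=\big(a(s),s^k,(0,-s^k)\big).
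\]
The curve $\sigma$ is smooth and the curve $\xi$ is polynomial. So each subanalytic function of $\xi(s)$ which occurs in \eqref{eq:main} has a convergent Puiseux expansion, with a common denominator $q$. The tame functions become smooth functions of $s^{1/q}$. Each of $V$ and the $\ell_i$ becomes a nonnegative integer power of $s^{1/q}$ times a positive analytic function of $s^{1/q}$. It follows that
\[
K_\Omega(\gamma(s),\gamma(s))=s^{j_0/q}\Big(\phi(s^{1/q})+\psi(s^{1/q})\,s^{1/q}\log s\Big)
\]
with $\phi,\psi$ smooth. The lower bound in Theorem \ref{thm:main} gives $\phi(0)>0$. Taylor's formula now gives the expansion.
\end{proof}

\subsection{Resolution of the singularity.}

We use two theorems of Hironaka. The first is uniformisation: a compact subanalytic set of dimension $k$ is the image of a compact real analytic manifold of dimension $k$ under an analytic map \cite[Theorem 0.1]{BM1}. The second is monomialisation \cite{BM2}: let an analytic function on a compact real analytic manifold be not identically zero on any component. After finitely many blowings-up with smooth centres, it is locally a monomial times a unit.

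\begin{proof}[Proof of Theorem \ref{thm:A}]
Cover $\partial\Omega$ by finitely many small open balls $U$ on which Theorem \ref{thm:main} applies, and take $e=0$. Since the boundary is analytic, $p$ and $\xi$ are subanalytic functions of $(z,w)$. On the part of $\overline\Omega\times\overline\Omega$ outside the sets $U\times U$, the kernel is smooth, and there we take $V=1$.

By cell decomposition, we obtain finitely many subanalytic cells $\Sigma\subset Y\cap(\Omega\times\Omega)$ of dimension $k$, whose closures cover $Y$, on each of which
\begin{equation}\label{eq:cell}
VK_\Omega=F_0(g)+\sum_iF_i(g)\,\ell_i\log\ell_i .
\end{equation}
Here the $F_i$ are smooth and $g$ is a bounded continuous subanalytic map on $\Sigma$. We include among the components of $g$ the positive functions $V$ and $\ell_i$, and the distances from $z$ and $w$ to $\partial\Omega$. We call these the distinguished components.

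Let $\Gamma$ be the graph of $g$ over $\Sigma$. Its closure is a compact subanalytic set of pure dimension $k$, and $\overline\Gamma\setminus\Gamma$ has smaller dimension. Let $X_\Sigma\to\overline\Gamma$ be a uniformisation. We discard the components of $X_\Sigma$ on which this map has generic rank less than $k$. The image is still closed and dense, so the map is still onto, and the preimage of $\Gamma$ is now dense in $X_\Sigma$.

The components of $g$ are coordinate functions on $\overline\Gamma$, so they define analytic functions on $X_\Sigma$. The distinguished ones are positive on a dense set. After blowing up $X_\Sigma$, we may assume that their product, and hence each of them, is locally a monomial times a unit. Since they are nonnegative, the exponents are even and the units are positive. Let $X$ be the disjoint union of the $X_\Sigma$, and let $\pi:X\to Y$ be the projection. It is analytic and surjective.

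In such a chart, the two boundary distances are positive where $x_1\cdots x_k\neq0$, so $\pi(x)\in\Omega\times\Omega$ there. Equation \eqref{eq:cell} holds on a dense subset of this set, and so on all of it by continuity. If $\ell_i=x^\beta u(x)$ with $u$ a unit, then
\[
\ell_i\log\ell_i=\ell_i\log u+\sum_j\beta_j\,\ell_i\log|x_j|,
\]
and $x_j$ divides $\ell_i$ whenever $\beta_j\neq0$. Dividing \eqref{eq:cell} by $V$, which is $x^\alpha$ times a positive unit, gives \eqref{eq:A}. When $Y$ is the diagonal, $VK_\Omega$ is bounded below by a positive constant, and letting $x\to0$ gives $\phi(0)>0$.
\end{proof}

\end{document}
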